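\documentclass[a4paper,11pt]{article}

\usepackage{amsthm, amssymb, amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{notation}[thm]{Notation}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\sK}{{}^{*}\!K}
\newcommand{\sZ}{{}^{*}\Z}
\newcommand{\lk}{\overline{\kappa}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\p}{\mathfrak{p}}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\ord}{ord}

\title{Uniform bounds for rational points on fewnomial varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
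Let $K$ be a number field, and let $X$ be a subvariety of a torus
defined over $K$ by equations involving at most $t$ monomials. We prove
that the number of $K$-points of $X$ outside its special set is bounded
in terms of $t$ and $K$ alone, whatever the dimension, the degrees and
the coefficients. We also prove that the $K$-points of a
positive-dimensional component of general type satisfy a further
equation with a bounded number of terms. This extends the uniformity
theorems of Caporaso--Harris--Mazur and Abramovich--Voloch from bounded
degree to a bounded number of terms. It gives, in every dimension, a
bound of the kind that Siegel conjectured for plane curves. The
Diophantine input is Vojta's height inequality, quoted from a recent
preprint of OpenAI.
\end{abstract}

\section{Introduction}\label{sec-intro}

\begin{defn}\label{def1}
Let $K\subset\C$ be a number field, let $t\geq 1$, and write $\G$ for
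the multiplicative group. A {\em $t$-nomial variety} over $K$ is the
zero set, in some $\G^n$, of a system of Laurent polynomials over $K$
that involves at most $t$ monomials altogether. The {\em special set}
$\Sp(X)$ of a variety $X$ is the union of its irreducible complex
subvarieties that are not of general type. We set
$$B(t,K)=\sup\ \#\big(X(K)\setminus\Sp(X)\big),$$
where $X$ runs over all $t$-nomial varieties over $K$.
\end{defn}

An irreducible variety is of general type if a smooth projective model
of it has big canonical divisor, and a point counts as a variety of
general type. Thus isolated points are never special, and an irreducible
curve has empty special set exactly when its genus is at least $2$. If
$n>t$, the monomials are constant on the cosets of a non-trivial
subtorus, so $\Sp(X)=X$. Hence only the case $n\leq t$ matters. The
system $x_1^2=\cdots=x_{t-1}^2=1$ shows that $B(t,K)\geq 2^{t-1}$.

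\bigskip

For isolated points, bounds independent of the degree are known. In one
variable they come from Descartes' rule if $K$ has a real place, and
from a theorem of H.W.~Lenstra~\cite{Lenstra} in general.
J.M.~Rojas~\cite{Rojas} treated isolated solutions in several variables.
These results count points over a completion of $K$, which is not
possible in positive dimension.

\bigskip

In dimension one the question goes back to C.L.~Siegel~\cite{Siegel}. He
conjectured in 1929 that the number of integer points on an irreducible
plane curve of positive genus can be bounded by the number of
coefficients of its equation. This fails in genus one, as examples of
Chowla show. J.~Mueller and W.M.~Schmidt~\cite{MS}, who discuss the
history, obtained for Thue equations $F(x,y)=h$ a bound that depends on
$h$ and on the number of terms of $F$.

\bigskip

Uniformity in the coefficients is predicted by the Bombieri--Lang
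conjecture. L.~Caporaso, J.~Harris and B.~Mazur~\cite{CHM} deduced from
it a bound for the number of $K$-points on curves of a given genus at
least $2$. D.~Abramovich and J.F.~Voloch~\cite{AV}, together with
Abramovich's fibered power theorem~\cite{Abr}, extended this to higher
dimension. These bounds hold within one algebraic family, and so depend
on the degree. A proof of Vojta's conjecture, which implies that of
Bombieri--Lang, has now appeared~\cite{OAI}. We use it to remove the
dependence on the degree.

\begin{thm}\label{thm1}
For every number field $K$ and every $t\geq 1$, we have
$B(t,K)<\infty$.
\end{thm}

In particular, if every subvariety of a $t$-nomial variety $X$ is of
general type, then $\#X(K)\leq B(t,K)$. A variety of general type of
dimension at least two may have infinitely many rational points on its
special set. The next result confines these as well.

\begin{thm}\label{thm2}
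There is a constant $B'(t,K)$ with the following property. Let $X$ be a
$t$-nomial variety over $K$, and let $Z$ be a positive-dimensional
irreducible component of $X_\C$ of general type. Then some Laurent
polynomial over $K$ with at most $B'(t,K)$ terms vanishes on
$Z\cap X(K)$ but not on $Z$.
\end{thm}

Affine $n$-space is a union of $2^n$ tori, so Theorem~\ref{thm1} holds
there with the bound $2^nB(t,K)$. Its simplest positive-dimensional case
is therefore Siegel's statement in genus at least two, for rational
points.

\begin{cor}\label{cor1}
Let $f\in K[x,y]$ be absolutely irreducible with at most $t$ terms. If
the curve $f=0$ has geometric genus at least $2$, then $f$ has at most
$4B(t,K)$ zeros in $K^2$.
\end{cor}

For diagonal equations with large exponents, the exceptional solutions
can be described explicitly, see Section~\ref{sec-diag}.

\begin{thm}\label{thm3}
There is a constant $C=C(n,K)$ such that, for all $a_1,\dots,a_n\in
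K^\times$ and all integers $d_1,\dots,d_n\geq C$, the equation
$$a_1x_1^{d_1}+\cdots+a_nx_n^{d_n}=1$$
has at most $C$ solutions in $K^n$ for which no non-empty subsum of the
left-hand side vanishes.
\end{thm}

All these results rest on the following inequality. It is the case of
the empty divisor in Vojta's conjecture for points of bounded
degree~\cite{Vojta}. Heights are absolute and logarithmic, and $\KK_V$
denotes a canonical divisor.

\begin{thm}[{\cite[Thm.~A]{OAI}}]\label{vojta}
Let $V$ be a smooth projective variety over a number field $k$, let $A$
be an ample divisor, and let $e\geq1$ and $\varepsilon>0$. Outside a
proper closed subset of $V$, all algebraic points $P$ with
$[k(P):k]\leq e$ satisfy
$$h_{\KK_V}(P)\leq\delta(P)+\varepsilon\,h_A(P)+O(1),\qquad
\delta(P)=\frac{\log|{\rm disc}\,k(P)|}{[k(P):\Q]}.$$
\end{thm}

The reference~\cite{OAI} is a very recent preprint, and we use its
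theorem without having checked its proof. Independently of it, this
paper proves that the statement of Theorem~\ref{vojta} implies
Theorems~\ref{thm1}, \ref{thm2} and~\ref{thm3}. Our arguments give no
explicit constants.

\bigskip

A $t$-nomial variety is the preimage of a linear space under a monomial
map. Given many rational points on it, we extract roots of their
quotients. This produces a point on a variety of general type, over a
field whose discriminant does not grow with the exponents. Vojta's
inequality then yields a direction along which the relevant exponents
are bounded. We treat that direction as an ordinary algebraic variable,
and argue by induction on the number of remaining variables.

The use of many points at once is the correlation method of~\cite{CHM}.
Exchanging radicals for discriminants by means of ramified covers is an
idea of Vojta~\cite{Vojta}. Treating unbounded exponents as nonstandard
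integers is familiar from the work of Fuchs, Mantova and
Zannier~\cite{FMZ}.

\section{Kummer covers and fibered powers}\label{sec-kummer}

All fields have characteristic zero and all varieties are
quasi-projective. A finitely generated regular field extension is of
general type if it is the function field of a variety that is
geometrically of general type. We write $\lk$ for the logarithmic
Kodaira dimension, computed on a resolution. It is additive on products,
and invariant under proper birational morphisms and finite \'etale
covers. For these facts and for the logarithmic Iitaka fibration
see~\cite[Ch.~11]{Iitaka}.

The following proposition collects the other known results that we need.

\begin{prop}\label{known}
In {\bf (a)}--{\bf (d)} the ground field $k$ is algebraically closed and
the varieties are irreducible.
\begin{description}
\item[(a)] Let $V$ be of general type. Then every finite extension of
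$k(V)$ is of general type. If $\xi$ is a generic point of $V$ over $k$,
its locus over any algebraically closed extension of $k$ is of general
type.
\item[(b)] Plurigenera are constant in smooth projective families.
\item[(c)] If the geometric generic fiber of a dominant morphism
$V\to V_1$ is irreducible and of general type, then
$\lk(V)\geq\lk(V_1)+\dim V-\dim V_1$.
\item[(d)] If $V$ is normal and has a finite morphism to a torus, then
$\lk(V)\geq0$. In case of equality, $V$ is a finite \'etale cover of a
translate of a subtorus.
\item[(e)] Let $k_1$ be finitely generated over $\Qb$, and let $V$ be a
geometrically irreducible variety of general type over $k_1$. For large
$m$, the field $k_1(V^m)$ has a subfield $L$ of general type over $\Qb$
such that $k_1(V^m)$ is algebraic over $k_1L$.
\end{description}
\end{prop}

Item {\bf (a)} follows from the ramification formula and easy
addition~\cite{Iitaka}. Item {\bf (b)} is due to Siu~\cite{Siu}, item
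{\bf (c)} is contained in~\cite[Thm.~1.2]{KP}, and item {\bf (d)}
in~\cite[Thms.~26 and~27]{Kawamata}. Item {\bf (e)} is the fibered power
theorem~\cite[Thm.~0.1]{Abr}. There $L$ is the function field of the
$m$-pointed birational moduli space, and the moduli map is generically
finite on the fibers by~\cite[Thm.~3.1]{Abr}. The statement passes from
$\C$ to $\Qb$ by spreading out and specializing.

\bigskip

From now on $T=\G^r$. For a morphism $\pi=(\pi_1,\dots,\pi_r):V\to T$,
we abbreviate $(\pi_1^{1/M},\dots,\pi_r^{1/M})$ to $\pi^{1/M}$.

\begin{lemma}\label{kummer}
Let $V$ be a smooth irreducible variety over an algebraically closed
field $k$, with $\lk(V)=\dim V$, and let $\pi:V\to T$ be proper. Then
$k(V)(\pi^{1/M})$ is of general type for all large $M$.
\end{lemma}
\begin{proof}
Let $\overline V$ be a smooth projective compactification with normal
crossing boundary $D$. Choose $c>0$ with $-cD\leq{\rm div}(\pi_l)\leq cD$
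for all $l$. Let $f:V'\to\overline V$ be a morphism from a smooth
projective model of $k(V)(\pi^{1/M})$, and put $D'=(f^*D)_{\rm red}$.
Logarithmic forms pull back to logarithmic forms, so
$$\KK_{V'}+D'\geq f^*(\KK_{\overline V}+D).$$
Let $\Delta$ be a component of $D'$. The valuation $\ord_\Delta$ has no
center on $V$. Since $\pi$ is proper, $\ord_\Delta(\pi_l)\neq0$ for some
$l$. This integer is a multiple of $M$, so $\ord_\Delta(f^*D)\geq M/c$.
Therefore $D'\leq(c/M)f^*D$ and
$$\KK_{V'}\geq f^*\big(\KK_{\overline V}+(1-c/M)D\big).$$
The right-hand side is big for large $M$, because bigness is an open
condition.
\end{proof}

We say that a morphism $\pi:W\to T$, with $W$ irreducible, has {\em
fibers of general type} if the components of the geometric generic fiber
of $W\to\overline{\pi(W)}$ are of general type. This includes
generically finite morphisms. The next lemma is a variant of Kawamata's
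structure theorem~\cite{Kawamata} that keeps track of the ground field.

\begin{lemma}\label{structure}
Let $W$ be geometrically irreducible over a field $k$, and let
$\pi:W\to T$ have fibers of general type. There are a geometrically
irreducible variety $I$, a morphism $\tau:I\to T$ and a homomorphism
$\gamma:\G^s\to T$ with finite kernel, all over $k$, such that:
\begin{description}
\item[(a)] $W$ is birational over $k$ to $I\times\G^s$, in such a way
that $\pi(i,z)=\tau(i)\,\gamma(z)$.
\item[(b)] For some $M$, the algebraic closure of $\bar k(I)$ in
$\bar k(W)(\pi^{1/M})$ is of general type over $\bar k$.
\end{description}
\end{lemma}
\begin{proof}
{\bf (a)} After a change of birational model, $W$ is smooth and $\pi$ is
proper. Applying Proposition~\ref{known}{\bf (c-d)} to the Stein
factorization of $\pi$ gives $\lk(W)\geq0$. After a further proper
modification, the logarithmic Iitaka fibration is a morphism $W\to I$
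over $k$. We have $\dim I=\lk(W)$, and the geometric generic fiber
$\Phi$ is irreducible with $\lk(\Phi)=0$.

The restriction of $\pi$ to $\Phi$ is proper, and has fibers of general
type by Proposition~\ref{known}{\bf (a)}. Let $\Phi\to\Phi_1\to T$ be
its Stein factorization. Then
$$0=\lk(\Phi)\geq\lk(\Phi_1)+\dim\Phi-\dim\Phi_1
\quad\mbox{and}\quad\lk(\Phi_1)\geq0.$$
Hence $\Phi\to\Phi_1$ is birational, and $\Phi_1$ is a finite \'etale
cover of a translate of a subtorus. So $\Phi_1$ is isomorphic to a torus
$\G^s$. Its units modulo constants form a lattice of rank $s$, in which
the $\pi_l$ generate a subgroup of finite index.

The absolute Galois group of $k(I)$ fixes the $\pi_l$, so it acts
trivially on this lattice. By Hilbert's Theorem~90, a basis of the
lattice is represented by functions $z_1,\dots,z_s\in k(W)$. Then
$k(W)=k(I)(z_1,\dots,z_s)$, and each $\pi_l$ is an element of
$k(I)^\times$ times a monomial in the $z_j$. The exponent matrix has
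rank $s$. Shrinking $I$, we obtain $\tau$ and $\gamma$.

\smallskip
\noindent {\bf (b)} We work over $\bar k$, and keep the smooth model $W$
that is proper over $T$. Put $S=\gamma(\G^s)$, choose a splitting
$T=S\times T'$, and write $\tau=(\tau_S,\tau')$. Let $W'$ be a component
of the pullback of $W$ by the isogeny
$\gamma\times{\rm id}:\G^s\times T'\to T$. Then
$$\bar k(W')=\bar k(I)(z,z'),\qquad\mbox{where}\quad
\gamma(z')=\tau_S\,\gamma(z).$$
The field $\bar k(I)(z'/z)$ is finite over $\bar k(I)$. Let $J$ be a
smooth model of it on which $\tau':J\to T'$ is proper. The varieties
$W'$ and $\G^s\times J$ are birational over $\G^s\times T'$, and both
are proper over it. Therefore
$$\lk(J)=\lk(W')=\lk(W)=\dim J.$$
By Lemma~\ref{kummer}, $\bar k(J)(\tau'^{1/M})$ is of general type for
large $M$. This field is algebraic over $\bar k(I)$. If $M$ is also a
multiple of the order of $\ker\gamma$, it is contained in
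$\bar k(W)(\pi^{1/M})$. Now apply Proposition~\ref{known}{\bf (a)}.
\end{proof}

\begin{notation}\label{not-q}
In the situation of Lemma~\ref{structure} we write $S=\gamma(\G^s)$, and
we let $q:T\to T/S\cong\G^{r-s}$ be the quotient map. Note that
$q\circ\pi$ factors through $I$, and that $S$ stabilizes
$\overline{\pi(W)}$.
\end{notation}

We come to the main geometric step. In it, ``general type'' refers to
the ground field $\Qb$, although $W$ may depend on transcendental
parameters.

\begin{prop}\label{correlation}
In the situation of Lemma~\ref{structure}, let $k$ be finitely generated
over $\Q$. Let $w_1,w_2,\dots$ be independent generic points of $W$ over
$k$ in some algebraically closed field, and put $u_j=\pi(w_j)$ and
$$F_{N,M}=\Qb\,k\big(w_1,\dots,w_N,\ (u_i/u_j)^{1/M}:\ i,j\leq N\big).$$
There are $N\geq2$ and $M$ such that, for each $j\leq N$, the
coordinates of $q(u_j/u_1)$ lie in a subfield of $F_{N,M}$ of general
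type over $\Qb$.
\end{prop}
\begin{proof}
Let $F$ be the union of all the $F_{N,M}$. Let $E$ be the union of the
subfields of $F$ of general type over $\Qb$; compare the Lang map
of~\cite{AbrLang}. A permutation of $w_1,\dots,w_N$ extends to an
automorphism of $F$ over $\Qb k$ that fixes the other $w_j$. This
automorphism preserves $F_{N,M}$ and $E$. We will see that the union
defining $E$ is directed. It is then enough to show that the coordinates
of $q(u_2/u_1)$ belong to $E$.

\smallskip
\noindent {\em Step 1: the field $E$.} Let $L\subset F$ be of general
type over $\Qb$, and let $\xi$ be a finite tuple in $F$ whose locus over
$\overline L$ is of general type. The algebraic closure of $L$ in
$L(\xi)$ is of general type by Proposition~\ref{known}{\bf (a)}. So is
$L(\xi)$, by Proposition~\ref{known}{\bf (c)} applied to projective
models.

By Proposition~\ref{known}{\bf (a)}, this applies when $\xi$ generates
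another subfield of general type. Hence the union is directed and $E$ is
a field. Any variety over $\overline E$ is defined over $\overline L$
for some $L$ in the union. We conclude:
\begin{equation}\label{closed}
\mbox{a tuple in $F$ whose locus over $\overline E$ is of general type
lies in $E$.}
\end{equation}
In particular $E$ is algebraically closed in $F$.

\smallskip
\noindent {\em Step 2: the $q(u_j)$ generate a field of finite
transcendence degree over $E$.} We may assume that $W$ is smooth. Put
$k_1=\Qb k(w_1)$ and take $M$ as in Lemma~\ref{structure}{\bf (b)}.
Consider the finite \'etale cover
$$\{(w,y)\in W\times T:\ y^M=\pi(w)/u_1\}$$
of $W_{k_1}$. Its connected component $W'$ through the rational point
$(w_1,1)$ is geometrically irreducible, with geometric function field
$\bar k_1(W)(\pi^{1/M})$. Thus the algebraic closure of $k_1(I)$ in
$k_1(W')$ is the function field of a variety $V$ of general type over
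$k_1$.

The points $w_2,w_3,\dots$ lift to points of $W'(F)$, which are
independent and generic over $k_1$. Their images $v_2,v_3,\dots\in V(F)$
are then independent and generic too. By
Proposition~\ref{known}{\bf (e)}, applied to any $m$ of them, every
$v_j$ is algebraic over $k_1E$. Since $q\circ\pi$ factors through $I$,
the same holds for every $q(u_j)$. The claim follows because $k_1$ has
finite transcendence degree.

\smallskip
\noindent {\em Step 3: a multiplicative relation.} Fix a coordinate of
$T/S$, and let $a_j$ be its value at $q(u_j)$. By Step~2, for large $m$
the locus $Z$ of
$$\xi=(a_2/a_1,\dots,a_m/a_1)$$
over $\overline E$ is a proper subvariety of $\G^{m-1}$. Let
$\rho:\G^{m-1}\to\G^e$ be the quotient by the identity component of the
stabilizer of $Z$. Then $e\geq1$, and $\rho(Z)$ is closed with finite
stabilizer.

Apply Lemma~\ref{structure} to the inclusion of $\rho(Z)$ in $\G^e$.
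Here $s=0$, since the stabilizer is finite. So for some $M'$ the locus
of $\rho(\xi)^{1/M'}$ over $\overline E$ is of general type. This tuple
lies in $F$, hence in $E$ by~(\ref{closed}). We obtain integers $n_j$,
not all zero, with
$$a_1^{n_1}\cdots a_m^{n_m}\in E.$$
Choose $i$ with $n_i\neq0$. Exchanging $w_i$ and $w_{m+1}$ and dividing,
we get $(a_i/a_{m+1})^{n_i}\in E$. Therefore $a_i/a_{m+1}\in E$, and one
more permutation gives $a_2/a_1\in E$.
\end{proof}

\section{Number fields}\label{sec-nf}

Fix the number field $K$ and a non-principal ultrafilter on $\N$. We
write ${}^*\!A$ for the ultrapower of $A$, and ``almost all $\nu$''
refers to the ultrafilter. An element of ${}^*\R$ is {\em finite} if its
absolute value is bounded by an ordinary real number. Heights and
valuations are extended termwise. By Northcott's theorem, an element
that is algebraic over $\sK$ and has finite height lies in $\Qb$.

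Varieties and morphisms over the field $\sK$ are meant in the ordinary
sense. Choosing representatives for their finitely many coefficients
gives sequences $W_\nu$, $\pi_\nu$ over $K$ of bounded degree. In
contrast, a {\em monomial map} $\phi:\G^n\to\G^r$ is a sequence of
homomorphisms $\phi_\nu$, that is, an $r\times n$ matrix over $\sZ$. Its
entries may be infinite.

\begin{defn}\label{def-system}
A {\em system of rank $n$} is a triple $(W,\pi,\phi)$, where $W$ is a
variety over $\sK$, $\pi:W\to T$ is a morphism, and $\phi:\G^n\to T$ is
a monomial map. We attach to it the varieties
$$X_\nu=\{(w,g)\in W_\nu\times\G^n:\ \pi_\nu(w)=\phi_\nu(g)\}.$$
We denote by $X$, $X(\sK)$ and $\Sp(X)$ the ultraproducts of the sets
$X_\nu(\C)$, $X_\nu(K)$ and $\Sp(X_\nu)$. The system is {\em dense} if
$W$ is geometrically irreducible and the projection of $X(\sK)$ is
Zariski dense in $W$.
\end{defn}

For a dense system and a countable field of definition $k\subset\sK$,
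there are points $(w_j,g_j)\in X(\sK)$, $j\geq1$, such that the $w_j$
are independent and generic over $k$. Indeed, each new $w_j$ has to
avoid countably many proper closed subsets. It can avoid any finite
number of them, and ultraproducts over $\N$ are countably saturated.

\bigskip

Vojta's inequality enters only through the following lemma.

\begin{lemma}\label{height}
Let $\PP_\nu$ be finite sets of primes of $K$, and let $R\in{}^*\R$ be
given by $R_\nu=\sum_{\p\in\PP_\nu}\log{\rm N}\p$. Let
$b_1,\dots,b_m\in\sK^\times$ be such that each $b_{i,\nu}$ is a unit
outside $\PP_\nu$. If a subfield $L$ of
$\Qb\,\sK(b_1^{1/M},\dots,b_m^{1/M})$ is of general type over $\Qb$,
then $h(a)/(1+R)$ is finite for every $a\in L$.
\end{lemma}
\begin{proof}
Choose a smooth projective model $V$ of $L$ on which $a$ is a morphism
to $\mathbb P^1$, and an ample divisor $A$, all defined over a number
field $k'\supset K$. The inclusion of $L$ gives a point $P=(P_\nu)$ of
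$V$ that is generic over $\Qb$. So any given proper closed subset of $V$
misses $P_\nu$ for almost all $\nu$.

After enlarging $k'$, almost every $P_\nu$ is defined over
$k'(b_{1,\nu}^{1/M},\dots,b_{m,\nu}^{1/M})$. This field has bounded
degree, and it is unramified over $k'$ away from $M$ and $\PP_\nu$. The
Dedekind--Hensel bound for the different gives
$\delta(P_\nu)\leq R_\nu+O(1)$.

Since $\KK_V$ is big, there is $c>0$ with $h_A\leq c\,h_{\KK_V}+O(1)$
outside a proper closed subset. Theorem~\ref{vojta} with
$\varepsilon=1/(2c)$ gives $h_A(P_\nu)\leq2cR_\nu+O(1)$ for almost all
$\nu$. Finally, $h(a_\nu)\leq c'h_A(P_\nu)+O(1)$ for some constant
$c'>0$.
\end{proof}

We now find a direction along which the exponents are bounded modulo
$S$. It will be the valuation vector of a quotient of two solutions.

\begin{prop}\label{direction}
Let $(W,\pi,\phi)$ be a dense system such that $\pi$ has fibers of
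general type. Apply Lemma~\ref{structure} over a finitely generated
field of definition $k\subset\sK$, and let $Q$ be the matrix of
$q\circ\phi$. If $q\circ\pi$ is not constant, there is a non-zero
$v\in\sZ^n$ such that $Qv$ has finite entries.
\end{prop}
\begin{proof}
Choose $(w_j,g_j)\in X(\sK)$ with the $w_j$ independent and generic over
$k$, and put $u_j=\pi(w_j)=\phi(g_j)$. Take $N$ and $M$ from
Proposition~\ref{correlation}. Let $\PP_\nu$ be the set of primes $\p$
for which at least one of the vectors
$$v_{\p,j}=\ord_\p(g_{j,\nu}/g_{1,\nu})\in\Z^n,\qquad 2\leq j\leq N,$$
is non-zero, and define $R$ as in Lemma~\ref{height}. The coordinates of
$u_i/u_j=\phi(g_i/g_j)$, for $i,j\leq N$, are units outside these sets.

Let $H$ be the sum of the heights of all coordinates of the points
$q(u_j/u_1)$, $2\leq j\leq N$. By Proposition~\ref{correlation} and
Lemma~\ref{height}, $H\leq c(1+R)$ for some $c\in\R$. As $q\circ\pi$ is
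not constant, some coordinate of $q(u_2/u_1)$ is transcendental, so $H$
is infinite. Therefore $R$ is infinite and $H\leq2cR$.

Every $a\in K^\times$ satisfies
$\sum_\p|\ord_\p(a)|\log{\rm N}\p\leq2[K:\Q]\,h(a)$. Hence, for almost
all $\nu$,
$$\sum_{\p\in\PP_\nu}\log{\rm N}\p\ \sum_{j=2}^N\|Q_\nu v_{\p,j}\|_1
\ \leq\ 4c\,[K:\Q]\sum_{\p\in\PP_\nu}\log{\rm N}\p,$$
and $\PP_\nu$ is not empty. So for some $\p\in\PP_\nu$ the inner sum is
at most $4c\,[K:\Q]$. Let $v_\nu$ be a non-zero vector among the
$v_{\p,j}$ for this prime.
\end{proof}

We call a subset of $X$ {\em sparse} if it has the form
$$\{(w,g)\in X:\ (w,\psi(g))\in D\},$$
where $\psi:\G^n\to\G^m$ is a monomial map and $D\subset W\times\G^m$ is
constructible over $\sK$. Finite unions of sparse sets are sparse. The
next result contains both Theorem~\ref{thm1} and Theorem~\ref{thm2}.

\begin{prop}\label{main}
For every system there is a sparse set $Y\subset X$ such that
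$X(\sK)\subset Y$ and $Y\setminus\Sp(X)$ is a finite set.
\end{prop}
\begin{proof}
We use induction on the rank $n$ and, for fixed $n$, on $\dim W$. There
is nothing to prove if $W$ is empty.

\smallskip
\noindent {\em Reductions.} Restrict the system to a locally closed
subvariety of $W$. Its sparse sets and its special points are then
sparse and special for the original system. We may therefore replace $W$
by each component of the closure of the projection of $X(\sK)$. Such a
component has dense rational points, so it is geometrically irreducible.
Thus we may assume that the system is dense. By induction on $\dim W$,
we may also remove a proper closed subset of $W$, and hence replace $W$
by any birational model on which $\pi$ is a morphism.

Suppose that $\pi$ does not have fibers of general type. Spread out $W$
and $\pi$ over a finitely generated $\Q$-subalgebra of $\sK$. By
resolution of singularities, generic smoothness and
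Proposition~\ref{known}{\bf (b)}, we can shrink $W$ so that, for almost
all $\nu$, no component of a fiber of $\pi_\nu$ is of general type. Each
point $(w,g)\in X_\nu$ lies on the subvariety
$\pi_\nu^{-1}(\pi_\nu(w))\times\{g\}$. So $\Sp(X)=X$, and we take $Y=X$.
From now on $\pi$ has fibers of general type.

\smallskip
\noindent {\em Rank zero.} By density $\pi$ is constant, so $W$ is of
general type. Suppose that $\dim W>0$. Apply
Proposition~\ref{known}{\bf (e)} to independent generic points in
$W(\sK)$. This gives a subfield $L\neq\Qb$ of $\Qb\,\sK$ of general type
over $\Qb$. By Lemma~\ref{height} with $R=0$, all its elements have
finite height, contradicting Northcott's theorem. So $W$ is a point and
we take $Y=X$. (This case is the argument of~\cite{CHM,AV}.)

\smallskip
\noindent {\em Positive rank.} By Lemma~\ref{structure} we may assume
that $W=I\times\G^s$ and $\pi(i,z)=\tau(i)\gamma(z)$. Let $Q$ be the
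matrix of $q\circ\phi$.

Suppose first that $q\circ\pi$ is constant and that $Q$ is injective on
$\sZ^n$. Then $q\circ\phi_\nu$ has finite kernel for almost all $\nu$.
The $g$-coordinates of any two points of $X(\sK)$ thus differ by roots
of unity of $K$, and so take finitely many values. For each such value
$g$, apply the case of rank zero to $W$ and $\pi/\phi(g)$.

In all other cases there is a non-zero $v\in\sZ^n$ with $Qv$ finite:
either $Q$ has a kernel, or Proposition~\ref{direction} applies. We may
take $v$ primitive. After a change of coordinates in ${\rm GL}_n(\sZ)$,
it is the first basis vector. Write $g=(x,y)\in\G\times\G^{n-1}$ and
$$\phi(x,y)=x^{c}\,\phi'(y),\qquad c\in\sZ^r.$$
The image of the cocharacter $c$ under $q$ is finite. The map $q$ is
surjective on cocharacters, and $\gamma(\Z^s)$ has finite index in the
cocharacter lattice of its kernel $S$. Therefore
$$c=c_0+\gamma(c_1)\qquad\mbox{with }c_0\in\Z^r\mbox{ and }c_1\in\sZ^s.$$
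The substitution $z'=z\,x^{-c_1}$ turns the equation
$\pi(i,z)=\phi(x,y)$ into
$$\tau(i)\,\gamma(z')\,x^{-c_0}=\phi'(y).$$
Since $c_0$ is finite, the left-hand side is an ordinary morphism
$\pi':W\times\G\to T$. We have obtained a system
$(W\times\G,\pi',\phi')$ of rank $n-1$, together with isomorphisms
$X_\nu\cong X'_\nu$ over $K$. These preserve rational points and special
points. The preimage of a sparse subset of $X'$ is sparse in $X$, as one
sees by appending $x$ and $x^{c_1}$ to the monomial map $\psi$. The
induction hypothesis completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
Suppose that there are $t$-nomial varieties $X_\nu\subset\G^{n_\nu}$
with more than $\nu$ non-special $K$-points. Then $n_\nu\leq t$, so we
may assume that $n_\nu=n$ is constant. Let $\phi_\nu:\G^n\to\G^t$ list
the monomials. Then $X_\nu=\phi_\nu^{-1}(W_\nu)$, where
$W_\nu\subset\G^t$ is defined by at most $t$ linear equations. This is a
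system in which $\pi$ is the inclusion. By Proposition~\ref{main}, the
ultraproduct of the sets $X_\nu(K)\setminus\Sp(X_\nu)$ is finite. This
is impossible, since their cardinalities tend to infinity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
Suppose that there are pairs $Z_\nu\subset X_\nu$ for which no
polynomial with at most $\nu$ terms has the required property. By
Proposition~\ref{known}{\bf (a)}, a very general complex point of
$Z_\nu$ is not in $\Sp(X_\nu)$. In particular $n_\nu\leq t$, and we
obtain a system as in the previous proof. Let $Y$ be given by
Proposition~\ref{main}.

Since $w=\phi(g)$ on $X$, the set $Y$ is the ultraproduct of sets
$Y_\nu\subset X_\nu$ defined by a fixed Boolean combination of
conditions
$$f_{1,\nu}(g)=0,\ \dots,\ f_{m,\nu}(g)=0.$$
Here the $f_{i,\nu}$ are Laurent polynomials over $K$ with a bounded
number of terms. For almost all $\nu$, the set $Y_\nu$ contains
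$X_\nu(K)$ and has only finitely many non-special points.

Let $f_\nu$ be the product of those $f_{i,\nu}$ that do not vanish
identically on $Z_\nu$. The dense open subset
$Z_\nu\setminus\{f_\nu=0\}$ of $Z_\nu$ is either contained in $Y_\nu$ or
disjoint from it. It has infinitely many non-special points, so it is
disjoint from $Y_\nu$. Thus $f_\nu$ vanishes on $Z_\nu\cap X_\nu(K)$,
and it has a bounded number of terms. This is a contradiction.
\end{proof}

\section{Diagonal equations}\label{sec-diag}

\begin{proof}[Proof of Theorem~\ref{thm3}]
Suppose that for each $\nu$ there is an equation with all exponents at
least $\nu$ and with more than $\nu$ solutions without vanishing
subsums. We obtain coefficients $a_i\in\sK^\times$ and infinite
exponents $d_i\in\sZ$. Let $\phi(x)=(x_1^{d_1},\dots,x_n^{d_n})$. Let
$W_0\subset\G^n$ be the locally closed set on which $\sum a_iw_i=1$ and
no non-empty subsum vanishes, and let $\pi$ be the inclusion.

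For this system $X(\sK)$ is infinite. Its projection to $W_0$ has finite
fibers, because $K$ has finitely many roots of unity. So the closure of
the projection has a component $W$ of positive dimension, and
$(W,\pi,\phi)$ is a dense system.

Let $S$ be as in Notation~\ref{not-q} and let $w\in W$. Since $S$
stabilizes the closure of $W$, we have $\sum a_iw_i\sigma_i=1$ for all
$\sigma\in S$. Group the terms according to the character
$\sigma\mapsto\sigma_i$ of $S$. By linear independence of characters, a
non-trivial character would give a vanishing subsum. Hence $S$ is
trivial and $q$ is the identity.

Proposition~\ref{direction} now gives a non-zero $v\in\sZ^n$ such that
$(d_1v_1,\dots,d_nv_n)$ is finite. This is impossible, since all the
$d_i$ are infinite.
\end{proof}

\end{document}
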